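\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Regular Boundary Points of Definable Domains]{Regular Boundary Points of Definable Domains for H\"ormander Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A boundary point of a domain is regular for an operator $L=X_1^2+\cdots+X_m^2+X_0$ if the diffusion generated by $L$, started at this point, leaves the domain immediately.
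We characterize regular points geometrically, for every smooth operator satisfying H\"ormander's condition and every domain definable in a polynomially bounded o-minimal structure, for example semialgebraic or subanalytic.
The criterion involves only the nilpotent approximation of $L$ and a weighted tangent cone of the complement of the domain.
For the heat equation, the kinetic Kolmogorov equation and sub-Laplacians on Carnot groups, it implies that the set of regular points is definable.
The criterion fails in every o-minimal structure that is not polynomially bounded.
\end{abstract}
\maketitle

\section{Introduction}

We fix a polynomially bounded o-minimal expansion of the real field, and the word ``definable'' refers to it. The reader may think of semialgebraic or globally subanalytic sets (see \cite{DM}). Domains will be definable, while the coefficients of operators will be arbitrary smooth functions.

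Let $X_0,\ldots,X_m$ be vector fields whose brackets span $\R^N$ at each point, and let $L=X_1^2+\cdots+X_m^2+X_0$. This class contains the Laplacian, the heat operator, sub-Laplacians and the Kolmogorov operator of kinetic theory. The solution of the Dirichlet problem for $L$ in a domain $\Omega$ is guaranteed to attain continuous boundary data only at the \emph{regular} points of $\partial\Omega$. It is a classical problem to recognize these points from the geometry of $\Omega$.

For the Laplacian, Wiener's test reduces the problem to the divergence of a series of capacities. There are tests of this kind for the heat operator \cite{EG}, for sums of squares \cite{NS,CL}, for Kolmogorov operators \cite{KLT} and for evolution operators built from bracket generating fields \cite{TU}. To apply them one still has to estimate infinitely many capacities or potentials, and the answer can be delicate. Petrovskii \cite{Pe} showed that a point may be regular for $\Delta-\partial_t$ and irregular for $\frac12\Delta-\partial_t$. Hansen and Hueber \cite{HH} showed that smooth domains in Carnot groups may have irregular points.

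The usual geometric conditions are only sufficient. They require an exterior ball or an exterior cone of the right homogeneity, see \cite{Bo,EK,Ma}. For a general drift $X_0$, Carfagnini, F\"oldes and Herzog \cite{CFH} obtained sufficient conditions from a control system associated with a rescaling of the diffusion. The closest predecessor of this paper is the work of Kaiser \cite{Ka} on the Laplacian. He proved that the regular points of a bounded subanalytic domain form a subanalytic set. We know of no corresponding result for the heat operator or for degenerate operators.

In this paper we solve the problem for all H\"ormander operators on definable domains. Remove from the complement of $\Omega$ the points where it has codimension at least two. Blow up the rest at a boundary point $z_0$, using the dilations of the nilpotent approximation $\hat X_0,\ldots,\hat X_m$. The limit is a definable cone $\C$. Let $\A$ be the closure of the set attainable from the origin by the system $\dot y=\hat X_0+\sum u_i\hat X_i$. We prove (Theorem \ref{main}) that $z_0$ is regular if, and only if, the part of $\C$ in the interior of $\A$ contains either a hypersurface or a piece of codimension two transverse to the span of $\hat X_1,\ldots,\hat X_m$. Nothing is claimed for arbitrary open sets, and nothing new is claimed for the Laplacian.

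The proof uses no Wiener test. A definable quantity that tends to zero along an arc does so like a power of the parameter. We deduce that the probability of hitting the complement at scale $r$ is either at least $c/\log(1/r)$ or at most $Cr^c$. The first bound is not summable over dyadic scales, and the second one is. Using tameness to decide a series of this kind is the approach of \cite{Ka}. Rescaling followed by the support theorem, which handles hypersurfaces, is in the spirit of \cite{CFH}. Logarithmic test functions near submanifolds of codimension two are classical, see \cite{Fr}.

Section \ref{sec:prelim} collects the facts about definable sets and nilpotent approximations that we need.
In Section \ref{sec:cone} we define the cone $\C$ and its \emph{essential points}, and show that submanifolds of $\C$ are limits of submanifolds of the rescaled complements.
Section \ref{sec:upper} contains upper bounds for hitting probabilities.
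The criterion is proved in Section \ref{sec:main}.
In Section \ref{sec:examples} we make it explicit for the classical operators, show that it is insensitive to the diffusion coefficients, and explain why polynomial boundedness is necessary.

\section{Preliminaries}\label{sec:prelim}

We assume $N\ge2$. The letters $C$ and $c$ denote positive constants that may change from line to line. We write $B(z,\rho)$ for a Euclidean ball and $\dim_aA$ for the local dimension of a definable set $A$ at $a$. The empty set has dimension $-\infty$.

\begin{remark}\label{facts}
We use definable choice and the following standard facts (see \cite{DM}, and \cite{YC} for (D3)).
\begin{itemize}
\item[(D1)] A definable function $h(r)$ has a limit in $[-\infty,\infty]$ as $r\to0^+$. For small $r$ we have $|h|\le r^c$ if the limit is $0$, and $|h|\ge r^{-c}$ if it is infinite. If $h>0$, then $r^M\le h\le r^{-M}$ for some $M$ and all small $r$.
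\item[(D2)] Let $p<\infty$. A definable set $A$ of dimension $k$ is a finite union of $C^p$ submanifolds. The set $\overline A\setminus A$, and the set of points of $A$ near which $A$ is not a $k$-dimensional $C^p$ submanifold, have dimension less than $k$. A definable map on an open set is $C^p$ outside a closed set of smaller dimension.
\item[(D3)] A $\rho$-separated subset of a given bounded definable set of dimension at most $k$ has at most $C\rho^{-k}$ points, for $\rho\le1$.
\item[(D4)] If a non-empty open set is covered by countably many definable sets, one of them has an interior point. This follows from Baire's theorem, as a definable set without interior is nowhere dense.
\end{itemize}
\end{remark}

\begin{definition}\label{regular}
Let $X_0,\ldots,X_m$ be smooth vector fields near $z_0\in\R^N$ which, together with their iterated brackets, span $\R^N$ at $z_0$. Then $L=\sum_{i=1}^mX_i^2+X_0$ is a \emph{H\"ormander operator} at $z_0$. Its diffusion $Y$ is the solution of
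\[
dY=\sqrt2\,\sum_{i=1}^mX_i(Y)\circ dB^i+X_0(Y)\,dt,\qquad Y_0=z_0.
\]
If $\Omega$ is open and $z_0\in\partial\Omega$, let $\tau=\inf\{t>0:Y_t\notin\Omega\}$. The point $z_0$ is \emph{regular} if $\Pb(\tau=0)=1$.
\end{definition}

\begin{remark}
By Blumenthal's law, $\Pb(\tau=0)$ is $0$ or $1$. Regularity means that the complement of $\Omega$ is not thin at $z_0$, which is equivalent to regularity for the Perron solution (see \cite{BH}). The notion is local, so we extend the fields with compact support whenever convenient. The index $i$ always runs over $1,\ldots,m$, and $j$ in $X_j$ over $0,\ldots,m$.
\end{remark}

\begin{definition}\label{adapted}
Let $y_1,\ldots,y_N$ be smooth definable coordinates centered at $z_0$, with positive integer weights $w_k$. Put $\delta_ry=(r^{w_1}y_1,\ldots,r^{w_N}y_N)$ and
\[
X_i^r=r\,(\delta_r^{-1})_*X_i,\qquad X_0^r=r^2(\delta_r^{-1})_*X_0 .
\]
The coordinates are \emph{adapted} if each $X_j^r$ has a limit $\hat X_j$ as $r\to0$, and the fields $\hat X_j$ satisfy H\"ormander's condition at $0$. These fields are the \emph{nilpotent approximation} of $L$.
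\end{definition}

\begin{remark}\label{existence}
Every H\"ormander operator has smooth coordinates with these properties. They are the privileged coordinates for the weights $1$ on $X_i$ and $2$ on $X_0$ (see \cite{Be} for equal weights, and \cite{BS,He} for arbitrary weights). Replacing each coordinate by its Taylor polynomial of degree greater than $\max w_k$ does not change the limits. So polynomial, hence definable, adapted coordinates always exist.

By Taylor's formula, $X_j^r-\hat X_j=O(r)$ with all derivatives on compact sets. The function $\hat X_iy_k$ is a weighted homogeneous polynomial of degree $w_k-1$, and $\hat X_0y_k$ is one of degree $w_k-2$. By homogeneity, the fields $\hat X_j$ satisfy H\"ormander's condition everywhere. They are triangular, so their diffusion $\hat Y$, started at $0$, does not explode.
\end{remark}

From now on we work in adapted coordinates, with $z_0=0$. Let
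\[
\|y\|=\max_k|y_k|^{1/w_k},\qquad D_a=\{\|y\|<a\}.
\]
The process $Y^r_s=\delta_r^{-1}Y_{r^2s}$ is the diffusion of $L^r=\sum(X_i^r)^2+X_0^r$. For each $r$, we let $\hat Y$ be driven by the same Brownian motion as $Y^r$. The exit times of $Y$, $Y^r$ and $\hat Y$ from $D_a$ are denoted by $\sigma_a$, $\sigma_a^r$ and $\hat\sigma_a$.

\begin{definition}\label{attainable}
A \emph{controlled path} is a solution of $\dot y=\hat X_0+\sum u_i\hat X_i$ with piecewise constant $u$. Let $\A$ be the closure of the set of points reached in positive time by controlled paths starting at $0$, and let $\A^\circ$ be its interior.
\end{definition}

By the support theorem \cite{SV}, the support of the law of $\hat Y|_{[0,T]}$, in the uniform topology, is the closure of the set of controlled paths starting at $0$. In particular, $\hat Y$ stays in $\A$.

\begin{lemma}\label{coupling}
{\rm(a)} Almost surely, $\sigma_a\to0$ as $a\to0$.

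{\rm(b)} $\Pb(\hat\sigma_3>T)\le Ce^{-cT}$.

{\rm(c)} Fix $a>0$ and let $\zeta=\min(\sigma^r_a,\hat\sigma_a)$. For small $r$ and all $T>0$,
\[
\E\sup_{s\le \min(T,\zeta)}|Y_s^r-\hat Y_s|^2\le Cr^2e^{CT}.
\]
Consequently $Y^r|_{[0,T]}$ converges in law to $\hat Y|_{[0,T]}$.
\end{lemma}

\begin{proof}
(a) If $Y$ stayed at $0$ for a positive time with positive probability, its quadratic variation and its drift would vanish there. Then all $X_j(0)$ would be zero, contrary to H\"ormander's condition.

(b) Let $y_k$ have the smallest weight. If $w_k=1$, then $\hat X_0y_k=0$ and the $\hat X_iy_k$ are constants. If $w_k\ge2$, then $\hat X_iy_k=0$, since no monomial has weighted degree $w_k-1$, and similarly $\hat X_0y_k$ is a constant. By H\"ormander's condition, these constants are not all zero. Thus $y_k(\hat Y_s)$ is a non-zero multiple of a Brownian motion or of $s$, and (b) follows.

(c) On $\overline D_a$ the It\^o coefficients of the two equations are uniformly Lipschitz and differ by $O(r)$. Apply the usual Gronwall estimate on successive time intervals of length one.
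\end{proof}

\section{The weighted tangent cone and essential points}\label{sec:cone}

Let $\Omega$ be a definable open set with $0\in\partial\Omega$. Let $K$ be the complement of $\Omega$ in a small closed ball centered at $0$, and put
\[
K^*=\{z\in K:\dim_zK\ge N-1\},\qquad K_r=\delta_r^{-1}K,\q K_r^*=\delta_r^{-1}K^*.
\]
These sets are closed and definable, and $\dim(K\setminus K^*)\le N-2$.

\begin{definition}\label{cone}
The \emph{weighted tangent cone} is the set
\[
\C=\{y\in\R^N:\lim_{r\to0}\dist(y,K_r^*)=0\}.
\]
Equivalently, it is the set of limits of $\delta_r^{-1}\gamma(r)$ over definable arcs $\gamma$ in $K^*$. It is closed, definable and invariant under the dilations $\delta_r$.
\end{definition}

\begin{definition}\label{essential}
A submanifold $S$ is \emph{transverse} to vector fields $Z_1,\ldots,Z_m$ at $a\in S$ if $T_aS$ and the vectors $Z_i(a)$ span $\R^N$. A point $a\in\C$ is \emph{essential} if one of the following holds.
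\begin{itemize}
\item[(E1)] $\dim_a\C\ge N-1$.
\item[(E2)] Near $a$, the set $\C$ is a $C^1$ submanifold of codimension two, transverse at $a$ to $\hat X_1,\ldots,\hat X_m$.
\end{itemize}
Note that the drift $\hat X_0$ does not appear in (E2).
\end{definition}

\begin{lemma}\label{rate}
For some $c>0$ and all small $r$, each point of $K_r^*\cap\overline D_2$ lies within distance $r^c$ of $\C\cap\overline D_2$.
\end{lemma}

\begin{proof}
Suppose that $r_k\to0$ and that points of $K^*_{r_k}\cap\overline D_2$ converge to $y$. The function $\dist(y,K_r^*)$ has a limit by (D1), and this limit must be $0$. So $y\in\C$. By compactness, the supremum of the distances in question tends to $0$. It is a definable function of $r$, and (D1) applies again.
\end{proof}

\begin{definition}\label{flat}
A point $z\in K_r$ is \emph{$\eta$-flat} if $K_r\cap B(z,\eta)$ is either the whole ball or a $C^2$ hypersurface with principal curvatures at most $1/\eta$ in absolute value.
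\end{definition}

By (D2), the points that are $\eta$-flat for some $\eta>0$ are dense in $K_r^*$.

\begin{lemma}\label{lift}
Let $S\subset\C$ be a non-empty definable $C^1$ submanifold of dimension $k<N$. After a permutation of the coordinates, there are a number $M\ge1$, an open box $U=U'\times U''\subset\R^k\times\R^{N-k}$, and maps $h_r:U'\to U''$ for small $r\ge0$, such that
\begin{itemize}
\item[\rm(i)] $h_r\to h_0$ in the $C^3$ norm, and the graph of $h_0$ is an open subset of $S$;
\item[\rm(ii)] for $r>0$, the graph $\Sigma_r$ of $h_r$ consists of $r^M$-flat points of $K_r$.
\end{itemize}
\end{lemma}

\begin{proof}
Write an open piece of $S$ as the graph of a $C^5$ map $h_0$ over an open set $W\subset\R^k$, and put $a(u)=(u,h_0(u))$. By definable choice, there is a definable map $\varphi(u,r)\in K_r^*$ such that $\varphi(u,r)$ is $\eta$-flat for some $\eta>0$ and
\[
|\varphi(u,r)-a(u)|\le\dist(a(u),K_r^*)+r.
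\]
Thus $\varphi(u,r)\to a(u)$ for each $u$.

By (D2), for $u$ outside a set of smaller dimension, $\varphi$ is $C^5$ near $(u,r)$ for all small $r$. By (D1), for each such $u$ there is an integer $M$ such that, for all $r\le1/M$, the map $\varphi$ is $C^5$ near $(u,r)$, the point $\varphi(u,r)$ is $r^M$-flat, and $|\varphi(u,r)|\le M$. By (D4), one value of $M$ works on a smaller open set $W$.

Shrinking $W$ further, we now bound the $u$-derivatives of $\varphi$ of order at most $5$, uniformly for small $r$. We use induction on the order. Let $\psi$ be a component of such a derivative. By (D1), for each $u$ there is an integer $l$ such that one of the inequalities
\[
|\psi(u,r)|\le l,\qquad \psi(u,r)\ge r^{-1/l},\qquad \psi(u,r)\le-r^{-1/l}
\]
holds for all $r\le1/l$. By (D4), the same inequality with the same $l$ holds on an open set. Since $\psi$ is a partial derivative of a uniformly bounded function, the mean value theorem excludes the last two inequalities.

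By the Arzel\`a--Ascoli theorem, $\varphi(\cdot,r)\to a$ in $C^4$ on compact subsets of $W$. Write $\varphi=(\varphi',\varphi'')$. Then $\varphi'(\cdot,r)$ tends to the identity, so for small $r$ it has an inverse on a fixed small box $U'$. Let $h_r$ be the composition of $\varphi''(\cdot,r)$ with this inverse.
\end{proof}

\section{Upper bounds for hitting probabilities}\label{sec:upper}

In the next two lemmas, $Z$ is either $Y$ or $\hat Y$. We write $Z_0,\ldots,Z_m$ for its vector fields, $\mathcal L$ for its generator, and $V$ for a neighborhood of $0$ on which H\"ormander's condition holds. For $\hat Y$ we take $V=\R^N$. Fix $a>0$ with $\overline D_a\subset V$, and let $\sigma$ be the exit time of $Z$ from $D_a$. Define finite measures $g\le G$ by
\[
g(F)=\E\int_\sigma^\infty e^{-s}\mathbf 1_F(Z_s)\,ds,\qquad G(F)=\E\int_0^\infty e^{-s}\mathbf 1_F(Z_s)\,ds .
\]

\begin{lemma}\label{density}
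The measure $g$ has a locally bounded density on $V$, also denoted by $g$. If $Z=\hat Y$, then $g(y)\le C|y-z|^3$ for $z\in\overline D_3\setminus\A^\circ$ and $|y-z|\le c$.
\end{lemma}

\begin{proof}
By It\^o's formula, $\int(\mathcal L-1)\phi\,dg=-\E\,e^{-\sigma}\phi(Z_\sigma)$ for each test function $\phi$. So $(\mathcal L^*-1)g=0$ outside $\partial D_a$. Similarly, $(\mathcal L^*-1)G=0$ outside $0$. The operator $\mathcal L^*-1$ is hypoelliptic on $V$ by H\"ormander's theorem \cite{Ho}. Hence $g$ is smooth on $D_a$, and $G$ is smooth on $V\setminus\{0\}$. As $g\le G$, this proves the first statement.

For $Z=\hat Y$, both measures vanish on the open set $\R^N\setminus\A$, and $z$ lies in the closure of this set. So $g$ vanishes to infinite order at $z$ if $\|z\|\le a/2$, and $G$ does if $\|z\|\ge a/2$. Now apply Taylor's formula.
\end{proof}

\begin{lemma}\label{box}
Let $z$ range over a compact subset of $V$, let $\rho$ be small, and let $\rho\le\theta\le1$. Let $\nu$ be a unit covector. Assume that either $\theta=1$ or $\nu(Z_i(z))=0$ for $i=1,\ldots,m$. Put
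\[
\Pi=\{y:|y-z|\le\rho,\ |\nu(y-z)|\le\theta\rho\}.
\]
Then
\[
\Pb\big(Z_s\in\Pi\text{ for some }s\in[\sigma,T]\big)\le Ce^T\theta\rho^{N-2}\sup_{B(z,2\rho)}g .
\]
\end{lemma}

\begin{proof}
Let $2\Pi$ be the double of $\Pi$ about $z$. On $2\Pi$ the It\^o coefficients of $Z$ are bounded, and $|\nu(Z_i)|\le C\theta$ for $i\ge1$. Start $Z$ in $\Pi$, and stop it at time $\kappa\rho^2$ or on leaving $2\Pi$. Here $\kappa\le1$. By Doob's inequality, the maximal displacement of $Z$ has $L^2$ norm at most $C\sqrt\kappa\rho$. That of $\nu(Z)$ has norm at most $C\sqrt\kappa\,\theta\rho+C\kappa\rho^2\le C\sqrt\kappa\,\theta\rho$. So for a small fixed $\kappa$, the process stays in $2\Pi$ during time $\kappa\rho^2$ with probability at least $1/2$.

If $p$ is the probability to be estimated, the strong Markov property gives $g(2\Pi)\ge ce^{-T}\rho^2p$. The volume of $2\Pi$ is at most $C\theta\rho^N$.
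\end{proof}

\begin{lemma}\label{log}
Let $\mathcal L=\sum Z_i^2+Z_0$ have smooth coefficients on an open set $U$. Let $f:U\to\R^2$ be a $C^3$ map such that the matrix $H=\sum_iZ_if\otimes Z_if$ is positive definite, and put $\varrho=|H^{-1/2}f|$. Where $\varrho>0$, we have
\begin{equation}\label{eq:log}
Z_i\varrho=O(1),\qquad \mathcal L\varrho=\varrho^{-1}+O(1),\qquad \mathcal L\log\varrho=O(\varrho^{-1}).
\end{equation}
The constants depend only on the $C^3$ norms of $f$ and of the fields, and on a lower bound for $H$.
\end{lemma}

\begin{proof}
The map $v=H^{-1/2}f$ is bounded in $C^2$, and $\sum_iZ_iv\otimes Z_iv=I+O(\varrho)$. For a smooth function $F$ on $\R^2\setminus\{0\}$, the chain rule gives
\[
\mathcal L(F(v))=(\Delta F)(v)+O\big(\varrho|D^2F(v)|+|DF(v)|\big).
\]
Take $F(v)=|v|$ and $F(v)=\log|v|$.
\end{proof}

\begin{proposition}\label{polar}
If $S\subset V$ is a $C^3$ submanifold of codimension at least two, then almost surely $Y_t\notin S$ for all $t>0$.
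\end{proposition}

\begin{proof}
By Lemma \ref{coupling}(a), it suffices to consider $t\in(\sigma_a,T]$ for fixed $a$ and $T$. If the codimension is at least three, cover a compact subset of $S$ by $C\rho^{3-N}$ balls of radius $\rho$. By Lemma \ref{box} with $\theta=1$, it is hit with probability at most $C\rho$, hence with probability $0$.

Let the codimension be two. Let $F\subset S$ be a compact set of points where $S$ is not transverse to $X_1,\ldots,X_m$. Cover $F$ by $C\rho^{2-N}$ balls $B(z,\rho)$ with $z\in F$. For each center choose a unit covector $\nu$ vanishing on $T_zS$ and on all $X_i(z)$. Then $|\nu(y-z)|\le C\rho^2$ on $F\cap B(z,\rho)$. Lemma \ref{box} with $\theta=C\rho$ again gives the bound $C\rho$.

The transverse points are covered by countably many small open sets $U$, with $S\cap U=\{f=0\}$ and $f$ as in Lemma \ref{log}. By \eqref{eq:log}, we may choose $U$ and $M$ so that $\log\varrho+M\varrho$ is bounded above and $L(\log\varrho+M\varrho)\ge0$ on $U\setminus S$. By optional stopping, the diffusion started in $U\setminus S$ reaches $\{\varrho=\varepsilon\}$ before leaving $U$ with probability $O(1/|\log\varepsilon|)$. So it does not reach $S$ before leaving $U$. By Lemma \ref{density}, the set of times spent in $S$ has measure zero. A visit to $S\cap U$ at time $t$ would therefore be preceded by a rational time $s$ with $Y_s\notin S$ and $Y([s,t])\subset U$. By the Markov property, this has probability $0$.
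\end{proof}

\begin{proposition}\label{upper}
Suppose that $\A^\circ$ contains no essential point, and let $F=\C\cap\overline D_2$. Then, for small $\varepsilon$ and all $T>0$,
\[
\Pb\big(\dist(\hat Y_s,F)\le\varepsilon\text{ for some }s\in[\hat\sigma_{1/2},T]\big)\le Ce^T\varepsilon^c .
\]
\end{proposition}

\begin{proof}
Let $\C_1=\{z\in\C:\dim_z\C\le N-2\}$. Let $S$ be the set of points near which $\C$ is a $C^2$ submanifold of dimension $N-2$. Let $E$ be the intersection of $\overline D_2$ with the closure of $(\C_1\setminus S)\cup(\overline S\setminus S)$. Then $\dim E\le N-3$ by (D2). By the hypothesis, $F\cap\A^\circ\subset E\cup S$, and $S$ is not transverse to $\hat X_1,\ldots,\hat X_m$ at any point of $\A^\circ$.

The definable function
\[
\kappa(z)=\sup_{y\in F\setminus\{z\}}\frac{\dist(y-z,T_zS)}{|y-z|^2}
\]
is locally bounded on $S$. The set $S_\eta=\{z\in S\cap F:\dist(z,E)\ge\eta\}$ is compact. By (D1), there is $M\ge1$ such that $\kappa\le\eta^{-M}$ on $S_\eta$ for small $\eta$.

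Write $\varepsilon=\rho^2$ and take $\eta=\rho^{1/(2M)}$. We split $F$ into three parts and apply Lemmas \ref{density} and \ref{box}, with $a=1/2$, to the $\varepsilon$-neighborhood of each.

{\bf Case 1:} $F\setminus\A^\circ$. Its $\varepsilon$-neighborhood is covered by $C\rho^{-N}$ balls of radius $2\rho$ centered in $F\setminus\A^\circ$. On their doubles $g\le C\rho^3$. The total contribution is at most $Ce^T\rho^{-N}\rho^{N-2}\rho^3=Ce^T\rho$.

{\bf Case 2:} the points within distance $\eta$ of $E$. By (D3), their $\varepsilon$-neighborhood is covered by $C\eta^{3-N}$ balls of radius $3\eta$. The contribution is at most $Ce^T\eta$.

{\bf Case 3:} $S_\eta\cap\A^\circ$. A maximal $\rho$-separated subset has at most $C\rho^{2-N}$ points $z$. For each of them choose a unit covector $\nu$ vanishing on $T_zS$ and on all $\hat X_i(z)$. Every point $y$ of the $\varepsilon$-neighborhood satisfies, for one of these $z$,
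\[
|y-z|\le2\rho,\qquad|\nu(y-z)|\le\eta^{-M}\rho^2+\rho^2\le2\rho^{3/2}.
\]
So Lemma \ref{box} applies with radius $2\rho$ and $\theta=\rho^{1/2}$. The contribution is at most $Ce^T\rho^{1/2}$.
\end{proof}

\section{The regularity criterion}\label{sec:main}

\begin{theorem}\label{main}
Let $\Omega\subset\R^N$ be a definable open set, and let $L$ be a H\"ormander operator at $z_0\in\partial\Omega$. Define $\C$ and $\A$ in any adapted coordinates at $z_0$. Then $z_0$ is regular if, and only if, $\A^\circ$ contains an essential point of $\C$.
\end{theorem}

We begin with the two types of essential points.

\begin{proposition}\label{caseone}
If $\A^\circ$ contains a point of type {\rm(E1)}, then $z_0$ is regular.
\end{proposition}

\begin{proof}
Choose a definable $C^1$ hypersurface $S\subset\C\cap\A^\circ$ and apply Lemma \ref{lift}. Shrinking the box, we may assume $U\subset\A^\circ$. Put $f_r(y',y'')=y''-h_r(y')$. The zeros of $f_r$ in $U$ belong to $K_r$.

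The fields $\hat X_0,\ldots,\hat X_m$ cannot all be tangent to the graph of $h_0$ everywhere, since then so would be their brackets. Hence, for some constant $u$, a short trajectory of $\hat X_0+\sum u_i\hat X_i$ lies in $U$ and has endpoints where $f_0$ takes opposite signs. This remains true after a small change of the initial point. That point lies in $\A$, so we may assume that it is reached from $0$ by a controlled path.

We obtain a controlled path $\gamma$ starting at $0$, and times $0<s_1<s_2$, such that $\gamma([s_1,s_2])\subset U$ and $f_0(\gamma(s_1))f_0(\gamma(s_2))<0$. For small $r$, every path in a fixed small uniform neighborhood of $\gamma$ meets $\{f_r=0\}$ during $[s_1,s_2]$. By the support theorem and Lemma \ref{coupling}(c), $Y^r$ lies in this neighborhood with probability at least $c$. So $\Pb(\tau\le r^2s_2)\ge c$ for all small $r$, and $\Pb(\tau=0)>0$.
\end{proof}

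\begin{proposition}\label{casetwo}
If $\A^\circ$ contains a point of type {\rm(E2)}, then $z_0$ is regular.
\end{proposition}

\begin{proof}
Choose a definable $C^1$ submanifold $S\subset\C\cap\A^\circ$ of codimension two that is everywhere transverse to $\hat X_1,\ldots,\hat X_m$. Apply Lemma \ref{lift}, put $f_r=y''-h_r(y')$, and fix a point $a_0$ on the graph of $h_0$. After shrinking the box $U$ about $a_0$, the matrices $\sum_iX_i^rf_r\otimes X_i^rf_r$ are uniformly positive definite on $U$ for small $r$. So Lemma \ref{log} applies to $L^r$ and $f_r$ with uniform constants, and the resulting function $\varrho$ is comparable to $|f_r|$. Put $\eta=r^M$ and $\varepsilon=\eta^3$.

{\bf Step 1: approaching $\Sigma_r$.}
Fix $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $a_0$. For $0\le s\le1$ consider
\[
w(y,s)=(1-s)\chi(y)\log(1/\varrho(y))+b\varrho(y).
\]
By \eqref{eq:log} and the inequality $\log(1/\varrho)\le1/\varrho$, we have
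\[
(\partial_s+L^r)w\ge-C\varrho^{-1}+b(\varrho^{-1}-C)\qquad\text{for }0<\varrho<1.
\]
Choose $b>0$ and $\varrho_0<1$, independent of $r$, so that the right side is non-negative for $\varrho\le\varrho_0$. Let $w_0=\log(1/\varrho_0)+b\varrho_0$. Let $U_0$ be an open neighborhood of $a_0$ on which $\chi=1$ and $\varrho<e^{-w_0-1}$ for all small $r$.

Start the diffusion of $L^r$ at $y\in U_0$. We claim that it reaches $\{\varrho\le\varepsilon\}\cap\operatorname{supp}\chi$ by time $1$ with probability at least $1/\log(1/\varepsilon)$. We may assume $\varrho(y)>\varepsilon$. Stop the process when $s=1$, or $\chi=0$, or $\varrho\in\{\varepsilon,\varrho_0\}$. At the stopping time, $w\le w_0+\log(1/\varepsilon)$ if $\varrho=\varepsilon$, and $w\le w_0$ otherwise. Along the stopped process $w$ is a bounded submartingale, and $w(y,0)\ge w_0+1$. The claim follows.

{\bf Step 2: hitting $K_r$.}
Now start the diffusion at a point within distance $C\varepsilon$ of some $z\in\Sigma_r$. The point $z$ is $\eta$-flat. If $B(z,\eta)\subset K_r$, the process is already in $K_r$. Otherwise $K_r$ contains the graph of a function $q$ over the disk of radius $c\eta$ in its tangent hyperplane at $z$, with $|q(x)|\le C|x|^2/\eta$.

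Let $\nu$ be the unit conormal of this hyperplane. Since $\Sigma_r\subset K_r$, it vanishes on $T_z\Sigma_r$. Thus $\nu$ is a linear combination of the components of $df_r(z)$, and $\sum_i\nu(X_i^r(z))^2\ge c$.

Put $\ell=\eta^2$. On $0\le s\le1$, the process $\ell^{-1}(Y^r_{\ell^2s}-z)$ differs from the Gaussian process $\sqrt2\sum_iX_i^r(z)\tilde B^i_s$ by $O(\eta)$, in $L^2$ for the uniform norm. Here $\tilde B$ is the rescaled driving Brownian motion. With probability bounded below, the Gaussian process stays in the unit ball while its $\nu$-component takes values above $c$ and below $-c$. In the ball $B(z,2\ell)$, the graph of $q$ lies within $C\ell^2/\eta=C\ell\eta$ of the hyperplane. So for small $r$ the diffusion crosses this graph by time $\ell^2$, with probability bounded below.

Combining the two steps by the strong Markov property, we get
\begin{equation}\label{eq:lower}
\Pb_y\big(Y^r\text{ hits }K_r\text{ by time }2\big)\ge\frac{c}{\log(1/r)}\qquad\text{for }y\in U_0 .
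\end{equation}

{\bf Step 3: summing over scales.}
Since $a_0\in\A$, the support theorem gives $s_0>0$ with $\Pb(\hat Y_{s_0}\in U_0)>0$. By Lemma \ref{coupling}(c), $\Pb(Y^r_{s_0}\in U_0)\ge c_0>0$ for small $r$. Let $r_k=\lambda^{-k}$, where $\lambda^2>(s_0+2)/s_0$. The intervals $I_k=[r_k^2s_0,\,r_k^2(s_0+2)]$ are disjoint.

Let $G_k$ be the event $\{Y^{r_k}_{s_0}\in U_0\}$, and let $E_k$ be the event that $Y$ hits $K$ during $I_k$. By \eqref{eq:lower}, for large $k$ the conditional probability of $E_k$, given the path up to the beginning of $I_k$, is at least $p_k=(c_1/k)\mathbf 1_{G_k}$.

Fix large $J<J'$, and put $P=\sum_{k=J}^{J'}p_k$ and $\Lambda=\sum_{k=J}^{J'}c_1/k$. Since $(1-p)e^p\le1$, successive conditioning gives
\[
\E\prod_{k=J}^{J'}(1-\mathbf 1_{E_k})e^{p_k}\le1.
\]
On the other hand, $P\le\Lambda$ and $\E P\ge c_0\Lambda$, so $\Pb(P\ge c_0\Lambda/2)\ge c_0/2$. Hence
\[
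\Pb(E_J\cup\cdots\cup E_{J'})\ge c_0/2-e^{-c_0\Lambda/2}.
\]
As $J'\to\infty$, we have $\Lambda\to\infty$. Thus $\Pb(\tau\le r_J^2(s_0+2))\ge c_0/2$ for all large $J$, and $\Pb(\tau=0)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Sufficiency is given by Propositions \ref{caseone} and \ref{casetwo}. Suppose that $\A^\circ$ contains no essential point. We show that, for small $r$,
\begin{equation}\label{eq:window}
\Pb\big(Y_t\in K^*\text{ for some }t\in[\sigma_r,\sigma_{2r}]\big)\le Cr^c.
\end{equation}
This is the probability that $Y^r$ hits $K_r^*$ during $[\sigma^r_1,\sigma^r_2]$.

Let $T=\alpha\log(1/r)$, with $\alpha>0$ small. Apply Lemma \ref{coupling}(b), and Lemma \ref{coupling}(c) with $a=4$. Outside an event of probability at most $Cr^{c\alpha}+Cr^{1-C\alpha}$, we have $\hat\sigma_3\le T$ and $|Y^r_s-\hat Y_s|\le r^{1/2}$ up to time $\min(T,\zeta)$. For small $r$ this implies
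\[
\hat\sigma_{1/2}\le\sigma_1^r\le\sigma_2^r\le\hat\sigma_3\le\min(T,\zeta).
\]
If in addition $Y^r_s\in K_r^*$ for some $s\in[\sigma^r_1,\sigma^r_2]$, then Lemma \ref{rate} shows that $\hat Y_s$ is within distance $r^{1/2}+r^{c}$ of $\C\cap\overline D_2$. By Proposition \ref{upper}, this has probability at most $Cr^{c'-\alpha}$, where $c'>0$ does not depend on $\alpha$. A small enough $\alpha$ gives \eqref{eq:window}.

Take $r=2^{-k}$. By the Borel--Cantelli lemma and Lemma \ref{coupling}(a), almost surely $Y$ avoids $K^*$ during some interval $(0,t_0)$. The set $K\setminus K^*$ is a finite union of $C^3$ submanifolds of codimension at least two. By Proposition \ref{polar}, its part near $z_0$ is not visited at positive times. So $\tau>0$ almost surely.
\end{proof}

\section{Heat, kinetic and Carnot operators}\label{sec:examples}

\begin{corollary}\label{invariance}
Let $L=\sum X_i^2+X_0$ be a H\"ormander operator. Let $(a_{ik})$ be a smooth symmetric positive definite matrix, and let $b_i$ be smooth functions. Then $L$ and
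\[
L'=\sum_{i,k=1}^m a_{ik}X_iX_k+\sum_{i=1}^m b_iX_i+X_0
\]
have the same regular points on every definable open set.
\end{corollary}

\begin{proof}
Using the square root of $(a_{ik})$, write $L'=\sum (X_i')^2+X_0'$. The fields $X_i'$ are obtained from the $X_i$ by an invertible smooth matrix, and $X_0'-X_0$ is a combination of the $X_i$. In coordinates adapted to $L$, the limits $\hat X'_i$ are obtained from the $\hat X_i$ by an invertible constant matrix, and $\hat X_0'=\hat X_0$. So these coordinates are adapted to $L'$, with the same set $\A$ and the same essential points.
\end{proof}

\begin{corollary}\label{heat}
Let $\Omega\subset\R^n_x\times\R_t$ be definable and open, and let $z_0=(x_0,t_0)\in\partial\Omega$. Form $\C$ with the weights $1$ for $x-x_0$ and $2$ for $s=t_0-t$. Then $z_0$ is regular for $\Delta-\partial_t$ if, and only if,
\[
\dim(\C\cap\{s>0\})\ge n-1.
\]
The same holds for $\sum a_{ik}\partial_i\partial_k+\sum b_i\partial_i-\partial_t$ with coefficients as in Corollary \ref{invariance}.
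\end{corollary}

\begin{proof}
These coordinates are adapted, and $\A^\circ=\{s>0\}$. At a $C^1$ point of $\C$, the tangent space contains the generator of the dilations. When $s>0$, this vector and the $\partial_{x_i}$ span $\R^{n+1}$. So the transversality in (E2) is automatic, and the statement follows from Theorem \ref{main} and (D2).
\end{proof}

\begin{corollary}\label{kinetic}
Let $L=\Delta_v-v\cdot\nabla_x-\partial_t$ on $\R^d_x\times\R^d_v\times\R_t$. At a boundary point $(x_0,v_0,t_0)$ of a definable open set, form $\C$ in the coordinates
\[
v-v_0,\qquad s=t_0-t,\qquad \xi=x-x_0-(t-t_0)v_0
\]
with the weights $1$, $2$ and $3$. The point is regular if, and only if, $\C\cap\{s>0\}$ has codimension at most one, or has a smooth point of codimension two where it is transverse to $\partial_{v_1},\ldots,\partial_{v_d}$.
\end{corollary}

\begin{proof}
In these coordinates $X_0=\partial_s-(v-v_0)\cdot\nabla_\xi$, so $L$ is its own nilpotent approximation. The system $\dot v=u$, $\dot\xi=-(v-v_0)$ is controllable in any positive time. Hence $\A^\circ=\{s>0\}$.
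\end{proof}

\begin{corollary}\label{definable}
Let $L$ be one of the operators in Corollaries \ref{heat} and \ref{kinetic}, or a sub-Laplacian on a Carnot group in exponential coordinates, or the heat operator of such a sub-Laplacian. Then the regular boundary points of a definable open set form a definable set. If the open set is semialgebraic, so is the set of its regular points.
\end{corollary}

\begin{proof}
On a Carnot group, graded exponential coordinates of $z_0^{-1}z$ are adapted at $z_0$, and $\A=\R^N$ by Chow's theorem. For the heat operator we add the coordinate $s=t_0-t$, and $\A^\circ=\{s>0\}$. Corollary \ref{invariance} reduces the operators of Corollary \ref{heat} to $\Delta-\partial_t$. So in each case the adapted coordinates depend polynomially on $z_0$, the fields $\hat X_i$ do not depend on $z_0$, and $\A^\circ$ is the whole space or a half-space. Limits, local dimensions and tangent spaces are definable in families. Thus the condition of Theorem \ref{main} is a definable condition on $z_0$.
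\end{proof}

\begin{example}
The dimension of $\C$ alone does not decide regularity. Consider the Heisenberg sub-Laplacian $X_1^2+X_2^2$ on $\R^3$, where $X_1=\partial_1-\frac12y_2\partial_3$ and $X_2=\partial_2+\frac12y_1\partial_3$. The weights are $(1,1,2)$. Let $\Omega$ be the complement of one of the horns
\[
\{y_3\ge0,\ y_1^2+y_2^2\le y_3^4\},\qquad\{y_2\ge0,\ |y_1|\le y_2^2,\ |y_3|\le y_2^3\}.
\]
For the first horn, $\C$ is a half of the $y_3$-axis. It is transverse to $X_1,X_2$, so the origin is regular. For the second horn, $\C$ is a half of the $y_2$-axis. The field $X_2$ is tangent to it, so the origin is irregular. For the Euclidean Laplacian, the origin is regular in both cases.
\end{example}

\begin{remark}\label{sharp}
An o-minimal expansion of the real field that is not polynomially bounded defines the exponential function \cite{Mi}. It therefore defines the domains
\[
\Omega_k=\{(x,t):-e^{-2}<t<0,\ x^2<k|t|\log\log(1/|t|)\}.
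\]
For every $k>0$, the cone $\C$ at the origin misses the half-plane $t<0$. But by Petrovskii's theorem \cite{Pe}, the origin is regular for $\partial_x^2-\partial_t$ when $k\le4$, and irregular when $k>4$. So Theorem \ref{main} and Corollary \ref{invariance} hold in an o-minimal structure exactly when it is polynomially bounded.
\end{remark}

\end{document}
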